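\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Definition*}{Definition}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}

\title[Uniqueness at the critical endpoint]{Uniqueness of Weak Solutions to Navier-Stokes and Hyperviscous Navier-Stokes Equations at the Critical Endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that distributional solutions of the 3D Navier-Stokes equations in $L^\infty_tL^3_x$ are unique and smooth. No energy inequality and no strong continuity in time are assumed. For the dissipation $(-\Delta)^\theta$ with $1\le\theta<5/4$, we prove uniqueness in the critical classes $L^\infty_tL^{p,q}_x$, where $p=3/(2\theta-1)$ and $q<\infty$. For $\theta$ close to J.-L. Lions' exponent $5/4$ this threshold is exact: we construct nonzero solutions with zero initial value in $L^\infty_tL^{p,\infty}_x$.
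\end{abstract}

\maketitle

\section{Introduction}

This paper is about the borderline between uniqueness and non-uniqueness for
\begin{align}\label{eq:NS}
\begin{cases}
\partial_t v+\dv(v\otimes v)+\nabla\pi+\nu(-\Delta)^\theta v=0,\\
\dv v=0,
\end{cases}
\end{align}
on $\Omega=\T^3$ or $\Omega=\R^3$, with $\nu>0$ and $1\le\theta<5/4$.

\begin{Definition*}[weak solutions]
A weak solution on $[0,T]$ is a divergence-free field $v\in C_{weak}([0,T];L^2+L^4)$ that satisfies \eqref{eq:NS} when tested against smooth divergence-free fields (of Schwartz class if $\Omega=\R^3$). A time $t$ is regular if $v$ is bounded on $J\times\Omega$ for some neighborhood $J$ of $t$ in $[0,T]$. Otherwise it is singular.
\end{Definition*}

On the torus $L^2+L^4=L^2$. The sum only serves to admit $L^3(\R^3)$. Every distributional solution in $L^\infty_t(L^2+L^4)$ has a weakly continuous representative.

J.-L. Lions \cite{Lions69} proved uniqueness in the energy class for $\theta\ge5/4$. Below this exponent, weak solutions with finite kinetic energy are not unique. This is due to Buckmaster and Vicol \cite{BV} for $\theta=1$, and to Luo and Titi \cite{LT} and Buckmaster, Colombo and Vicol \cite{BCV} for $\theta<5/4$. These results raise the question of how much integrability restores uniqueness. The scaling of \eqref{eq:NS} points to $L^\infty_tL^p_x$ with
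\begin{align*}
p=\frac{3}{2\theta-1},
\end{align*}
and $p>2$ exactly when $\theta<5/4$.

For $\theta=1$, weak solutions are unique in $L^s_tL^r_x$ when $2/s+3/r\le1$ and $r>3$ \cite{FJR}. They are also unique in $C_tL^3_x$ \cite{FLT,Meyer,LM}. In dimension $d\ge4$, P.-L. Lions and Masmoudi \cite{LM} removed the continuity in time and obtained uniqueness in $L^\infty_tL^d_x$. In three dimensions, the uniqueness theorem of Kozono and Sohr \cite{KS} and the regularity theorem of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS} cover $L^\infty_tL^3_x$, but they concern solutions with finite dissipation. Convex integration has shown that this is a real restriction on a weak solution. To our knowledge, uniqueness of weak solutions in $L^\infty_tL^3_x$ has remained open.

In the other direction, non-uniqueness has been brought arbitrarily close to some critical spaces in \cite{CL22,CL23,LQZZ}. It holds in several critical spaces that do not embed into $L^2_{loc}$; see \cite{CP,CDP,Fujii,CH}. Non-unique Leray-Hopf solutions for $\theta=1$ have been constructed in \cite{HWY,HQSZ,CIJP}, and those of \cite{HQSZ} belong to $L^\infty_tL^{3,\infty}_x$. They start from singular data, as they must by weak-strong uniqueness. We know of no earlier weak solution that leaves the state of rest while remaining bounded in a critical Lorentz space.

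Our first result settles the endpoint.

\begin{Theorem}\label{Thm:Uniq}
Let $\theta\in[1,5/4)$ and $p=3/(2\theta-1)$.
\begin{enumerate}
\item[(i)] Let $1\le q<\infty$. Two weak solutions in $L^\infty(0,T;L^{p,q})$ with the same initial value coincide on $[0,T]$.
\item[(ii)] If $\theta=1$, every weak solution in $L^\infty(0,T;L^3)$ is smooth on $(0,T]\times\Omega$.
\item[(iii)] Let $v\in C([0,T];L^2)$ be a weak solution such that $v(t)\in L^p$ for all but countably many $t$. Then $v\in L^2(0,T;H^\theta)$, and $v$ satisfies the energy equality between any two times.
\end{enumerate}
\end{Theorem}

The second result shows that, near Lions' exponent, the condition $q<\infty$ cannot be dropped.

\begin{Theorem}\label{Thm:Nonuniq}
There is $\theta_0<5/4$ such that the following holds for $\theta\in(\theta_0,5/4)$. Let $\bar v\in L^\infty(0,T;L^{p,\infty}\cap L^\infty)$ be a weak solution, for instance $\bar v=0$. Then there are infinitely many weak solutions
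\begin{align*}
v\in L^\infty(0,T;L^{p,\infty}),\qquad v(0)=\bar v(0),\qquad v-\bar v\in C([0,T];L^2).
\end{align*}
The singular times of each of them form a set of measure zero.
\end{Theorem}

Thus for these $\theta$, weak solutions are unique in $L^\infty_tL^{p,q}_x$ if and only if $q<\infty$. The failure at $q=\infty$ occurs for every initial value in $L^p$: apply Theorem \ref{Thm:Nonuniq} to the local solution of Lemma \ref{Lemma:local}, starting at a positive time.

\begin{Remark}
Part (iii) of Theorem \ref{Thm:Uniq} assumes no bound on $\|v(t)\|_{L^p}$. It says that any solution in $C_tL^2_x$ that violates the energy equality, such as those of \cite{BV,LT}, lies outside $L^p$ at uncountably many times. By \cite{BCV}, ``all but countably many'' cannot be weakened to ``almost all''.
\end{Remark}

\begin{Remark}
The same dichotomy holds in Besov spaces. Since $B^{5/2-2\theta}_{2,q}\subset L^{p,q}$, uniqueness holds in $L^\infty_tB^{5/2-2\theta}_{2,q}$ for $q<\infty$, and in particular in $L^\infty_tH^{5/2-2\theta}$. The solutions of Theorem \ref{Thm:Nonuniq} with $\bar v=0$ belong to $L^\infty_tB^{5/2-2\theta}_{2,\infty}$, by Lemma \ref{Lemma:linear}.
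\end{Remark}

\begin{Remark}
Theorem \ref{Thm:Nonuniq} falls short of the full range. The proof gives $\theta_0=5/4-1/2800$, which we have not optimized, and the method does not reach $\theta=1$. We do not decide whether a Navier-Stokes solution in $L^\infty_tL^{3,\infty}_x$ can leave the state of rest. Nor do we decide this in the class $L^\infty_tL^2_x\cap L^2_tH^\theta_x$.
\end{Remark}

We now describe the proofs. Theorem \ref{Thm:Uniq} combines two known mechanisms, neither of which suffices alone. Meyer's estimate \cite{Meyer} gives uniqueness when the solution is bounded up to a uniformly small part in $L^{p,\infty}$. The energy argument of \cite{KS} gives uniqueness when the solution is known to obey an energy balance. We apply Baire's theorem on the perfect part of the set of singular times, a classical device from the proof of the Looman-Menchoff theorem. It gives uniform smallness on a portion of that set. The energy argument carries the smallness across the gaps, and Meyer's estimate then shows that the portion is not singular after all.

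The usual convex integration schemes lose a little against scaling, because the ratio of consecutive frequencies tends to infinity. For Theorem \ref{Thm:Nonuniq} we keep this ratio fixed and use a self-similar tree of blocks, with at most one block of each size active at any time. The blocks are truncated Mikado flows \cite{DS}; switching blocks on one at a time is in the spirit of \cite{CL22,BCK}. As in \cite{CP,CDP}, the remaining error is absorbed by a corrector that is small in a critical norm. Here, however, the blocks are very large in that norm, and the corrector cannot be treated as a perturbation of them. We therefore let the amplitudes of the smaller blocks depend on the corrector, so that they cancel its interaction with the larger ones. All amplitudes and the corrector are then found by a single contraction.

\section{Outline}

\subsection{Main lemmas}

We normalize $\nu=1$ and write
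\begin{align*}
A=(-\Delta)^\theta,\qquad \alpha=2\theta-1=\frac3p,\qquad \kappa=5-4\theta=3-2\alpha,\qquad \gamma=\frac{\alpha}{2\theta}.
\end{align*}
Let $X=L^{p,\infty}(\Omega)$, with the norm $\|f\|_X=\sup_E|E|^{1/p-1}\int_E|f|$. Here and below $E$ ranges over sets of finite positive measure. Define
\begin{align*}
\cK(\varepsilon,M)=\Big\{f:\ \int_E|f|\le\varepsilon|E|^{1-1/p}+M|E|\ \text{ for all }E\Big\}.
\end{align*}
This set is closed under weak convergence in $L^2+L^4$. By truncation at height $M$, it consists of the sums $f_1+f_2$ with $\|f_1\|_X\le\varepsilon$ and $|f_2|\le M$. If $f\in L^{p,q}$ with $q<\infty$, then for every $\varepsilon>0$ we have $f\in\cK(\varepsilon,M)$ for some $M$. Also $L^2\cap\cK(\varepsilon,M)\subset X$, since $p>2$.

Let $\mathbb P$ be the Leray projection and put
\begin{align*}
\cT F(t)=-\int_0^te^{-(t-s)A}\,\mathbb P\dv F(s)\,ds.
\end{align*}
Testing \eqref{eq:NS} with solutions of the backward heat equation shows, as usual, that it is equivalent to
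\begin{align}\label{eq:mild}
v(t)=e^{-tA}v(0)+\cT(v\otimes v)(t).
\end{align}
The same holds with any other initial time.

\begin{Lemma}[Local solutions]\label{Lemma:local}
There are $\varepsilon_1>0$ and $C_1\ge1$ such that for each $M\ge1$ there is $\tau\in(0,1]$ with the following property. For every divergence-free $g\in X\cap\cK(\varepsilon_1,M)$ there is a weak solution $V\in L^\infty(0,\tau;X)$ with
\begin{align*}
V(0)=g,\qquad V(t)\in\cK(C_1\varepsilon_1,C_1M),\qquad \|V(t)\|_{L^\infty}\le C_1t^{-\gamma}.
\end{align*}
Let $v$ be a weak solution on $[0,b]$, $b\le\tau$, with $v(0)=g$. Then $v=V$ on $[0,b]$ in each of the following cases:
\begin{enumerate}
\item[(a)] $v(t)\in\cK(C_1\varepsilon_1,C_1M)$ for all $t\in[0,b]$;
\item[(b)] $v$ belongs to $C_tL^2$ or to $L^\infty_tX$, and has at most countably many singular times.
\end{enumerate}
\end{Lemma}

\begin{Lemma}[Countability]\label{Lemma:count}
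Let $v$ be a weak solution in $C([0,T];L^2)$ or in $L^\infty(0,T;X)$. Suppose that for all but countably many $t$ there is $M$ with $v(t)\in\cK(\varepsilon_1,M)$. Then $v$ has at most countably many singular times.
\end{Lemma}

\begin{Lemma}[Construction]\label{Lemma:tree}
Let $0<\kappa\le1/700$ and let $\bar v$ be as in Theorem \ref{Thm:Nonuniq}. There is $c>0$ such that, for every sufficiently large $\lambda\in2^{\mathbb N}$, there is a weak solution $v=\bar v+w+z$ with $v(0)=\bar v(0)$ and
\begin{align*}
c\lambda\le\|w\|_{L^\infty_tX}<\infty,\qquad\|z\|_{L^\infty_tX}\le\lambda^{-3}.
\end{align*}
Moreover, $w$ is bounded near each time outside a compact set of measure zero.
\end{Lemma}

We will also use the following consequence of Lemma \ref{Lemma:linear} below:
\begin{align}\label{eq:L2cont}
v\in L^\infty_tX\quad\Longrightarrow\quad\cT(v\otimes v)\in C_tL^2.
\end{align}

\begin{proof}[Proof of Theorem \ref{Thm:Uniq}]
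(i) We may assume $q>1$, so that $L^{p,q}$ is reflexive. By weak continuity, each of the two solutions lies in $L^{p,q}$ at \emph{every} time. By Lemma \ref{Lemma:count}, both have countably many singular times. Let $t_*$ be maximal such that they agree on $[0,t_*]$. Their common value at $t_*$ lies in some $\cK(\varepsilon_1,M)$. If $t_*<T$, Lemma \ref{Lemma:local}(b) shows that they agree beyond $t_*$, a contradiction.

(iii) By Lemma \ref{Lemma:count} the closed set $\Sigma$ of singular times is countable. The function $\phi(t)=\|v(t)\|_{L^2}^2$ is continuous. Off $\Sigma$ it is locally absolutely continuous, with $\phi'=-2\|A^{1/2}v\|^2_{L^2}$. A continuous function that is locally non-increasing outside a countable set is non-increasing. The measure $d\phi$ has no atoms, so it does not charge $\Sigma$. This is the energy equality.

(ii) Let $\Omega=\T^3$. By \eqref{eq:L2cont} and (iii), $v\in L^\infty_tL^2\cap L^2_tH^1$, and the pressure lies in $L^\infty_tL^{3/2}$. By \cite[Theorem 1.4]{ESS}, a solution with these properties that belongs to $L^\infty_tL^3$ in a parabolic cylinder is H\"older continuous in the closed cylinder of half the size. So $v$ is bounded for $t\ge\eta$, for each $\eta>0$, and hence smooth.

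Let $\Omega=\R^3$. By (i), $v$ agrees with Kato's solution \cite{Kato} in $C([0,T^*);L^3)$ as long as both are defined. That solution is smooth for $t>0$, and by \cite{GKP} its $L^3$ norm is unbounded if its maximal time $T^*$ is finite. Hence $T^*>T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Nonuniq}]
Take the solutions of Lemma \ref{Lemma:tree}. Their norms in $L^\infty_tX$ tend to infinity with $\lambda$, so infinitely many are distinct. By \eqref{eq:mild} and \eqref{eq:L2cont}, $v-\bar v\in C_tL^2$. On an interval where $w$ is bounded, $v$ takes values in $\cK(\lambda^{-3},M)$ for some $M$. For large $\lambda$, Lemma \ref{Lemma:local}(a) shows that all interior times of this interval are regular.
\end{proof}

\section{The category argument}

\subsection{Linear estimates}

For $s>0$ put $r=s^{1/(2\theta)}$ and $P_r(x)=r^{-3}(1+|x|/r)^{-4}$. Let $\Gamma_s$ and $O_s$ be the kernels of $e^{-sA}$ and $e^{-sA}\mathbb P\dv$. Then
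\begin{align}\label{est-kernel}
|\Gamma_s|+r|O_s|+r^2|\nabla O_s|+r^{1+2\theta}|\partial_sO_s|\lesssim P_r.
\end{align}
On $\R^3$ this follows by scaling, because the singular terms of the symbols at the origin are homogeneous of degree at least one. On $\T^3$ it follows by periodization, for $s$ in a bounded interval. Consequently
\begin{align}\label{est-Young}
\|O_s*F\|_{L^b}\lesssim r^{-1+3/b-3/a}\|F\|_{L^a},\qquad1\le a\le b\le\infty.
\end{align}
One may use $L^{a,\infty}$ on the right if $1<a<b$, and on both sides if $1<a=b<\infty$. In particular,
\begin{align}\label{est-Volterra}
\|\cT F(t)\|_Y\lesssim\int_0^t(t-s)^{\gamma-1}\|F(s)\|_Y\,ds,\qquad Y=X\text{ or }Y=L^b.
\end{align}

The first bound in the next lemma is Meyer's estimate \cite{Meyer}.

\begin{Lemma}\label{Lemma:linear}
If $F\in L^\infty_tL^{p/2,\infty}$, then $\sup_t\|\cT F(t)\|_X\lesssim\|F\|_{L^\infty_tL^{p/2,\infty}}$. Moreover $\cT F\in C_tL^2\cap L^\infty_tB^{\kappa/2}_{2,\infty}$.
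\end{Lemma}

\begin{proof}
Let $F$ have norm one. Split the integral defining $\cT F(t)$ into the parts $t-s\le\sigma$ and $t-s>\sigma$. By \eqref{est-Young}, the first is $O(\sigma^\gamma)$ in $L^{p/2,\infty}$ and the second is $O(\sigma^{-\gamma})$ in $L^\infty$. Since $p/2>1$,
\begin{align*}
\int_E|\cT F(t)|\lesssim\sigma^\gamma|E|^{1-2/p}+\sigma^{-\gamma}|E|.
\end{align*}
Choose $\sigma^\gamma=|E|^{1/p}$ to obtain the bound in $X$.

Since $p/2<2$, \eqref{est-Young} also shows that the first part is $O(\sigma^{\kappa/(4\theta)})$ in $L^2$, uniformly in $t$. The second part is continuous in $L^2$. Hence $\cT F\in C_tL^2$. Finally, by Bernstein's inequality, the part of $O_s*F$ at frequency $2^j$ has $L^2$ norm $\lesssim2^{j(2\alpha-1/2)}\exp(-cs2^{2\theta j})$. Integration in $s$ gives $2^{-j\kappa/2}$.
\end{proof}

\subsection{Local solutions}

\begin{proof}[Proof of Lemma \ref{Lemma:local}]
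Define $\tau$ by $\tau^\gamma M=\varepsilon_1$, where $\varepsilon_1\le1$ will be taken small. For fields on $[0,\tau]$ set
\begin{align*}
\|f\|_Y=\inf\{\varepsilon:\ f(t)\in\cK(\varepsilon,\varepsilon\tau^{-\gamma})\text{ for all }t\},\qquad\|f\|_Z=\|f\|_Y+\sup_tt^\gamma\|f(t)\|_{L^\infty}.
\end{align*}
Split each factor into a part in $X$ and a bounded part. Lemma \ref{Lemma:linear} and \eqref{est-Volterra} then give, with constants independent of $\tau$,
\begin{align}\label{est-bilinear}
\|\cT(f\otimes f')\|_Y\lesssim\|f\|_Y\|f'\|_Y,\qquad\|\cT(f\otimes f')\|_{L^\infty_tX}\lesssim\|f\|_Y\|f'\|_{L^\infty_tX}.
\end{align}
We also have $\|\cT(f\otimes f')\|_Z\lesssim\|f\|_Z\|f'\|_Z$. Indeed, the integrand in $\cT(f\otimes f')(t)$ is bounded in $L^\infty$ by $C(t-s)^{\gamma-1}t^{-2\gamma}\|f\|_Z\|f'\|_Z$. For $s>t/2$ this follows from the $L^\infty$ bounds, and for $s<t/2$ from the same splitting and \eqref{est-Young}.

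Since $\|e^{-tA}g\|_Z\lesssim\varepsilon_1$, Picard iteration gives a solution $V$ with $\|V\|_Z\le C_1\varepsilon_1$, where $C_1$ does not depend on the small number $\varepsilon_1$. By the second bound in \eqref{est-bilinear}, the iterates are bounded in $L^\infty_tX$. Hence so is $V$.

In case (a), $\|v\|_Y\le C_1\varepsilon_1$ on $[0,b]$. Then \eqref{est-bilinear} gives $\|v-V\|_Y\le CC_1\varepsilon_1\|v-V\|_Y$, so $v=V$.

In case (b), let $d=v-V$. By \eqref{eq:mild} and \eqref{eq:L2cont}, under either hypothesis we have $d\in C([0,b];L^2)$ and $d(0)=0$. On a compact interval of positive regular times, both $v$ and $V$ are bounded. There $v\otimes v-V\otimes V\in L^\infty_tL^2$. As $\theta\ge1$, linear theory gives $d\in L^2_tH^\theta$ and
\begin{align*}
\frac12\frac{d}{dt}\|d\|_{L^2}^2+\|A^{1/2}d\|_{L^2}^2=-\int(v\cdot\nabla d)\cdot d+\int(d\cdot\nabla d)\cdot V.
\end{align*}
The first integral vanishes. For the second we use the embeddings
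\begin{align*}
H^\theta\subset L^{\frac6{3-2\theta},2},\qquad H^{\theta-1}\subset L^{\frac6{5-2\theta},2},\qquad\frac{3-2\theta}6+\frac{5-2\theta}6+\frac1p=1.
\end{align*}
H\"older's inequality in Lorentz spaces bounds that integral by
\begin{align*}
CC_1\varepsilon_1\|d\|_{H^\theta}^2+C_1M\|d\|_{L^2}\|\nabla d\|_{L^2}.
\end{align*}
For small $\varepsilon_1$ we obtain $\frac d{dt}\|d\|_{L^2}^2\le C_M\|d\|_{L^2}^2$. The constant $C_M$ depends on $M$, but not on the bound for $v$. So the continuous function $e^{-C_Mt}\|d(t)\|_{L^2}^2$ is locally non-increasing outside a countable set. It is therefore non-increasing, and $d=0$.
\end{proof}

\subsection{The set of singular times}

\begin{proof}[Proof of Lemma \ref{Lemma:count}]
Suppose that the closed set $\Sigma$ of singular times is uncountable. By the Cantor-Bendixson theorem there is a nonempty perfect set $\Sigma_*\subset\Sigma$ such that $\Sigma\setminus\Sigma_*$ is countable. For $M\in\mathbb N$, the sets
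\begin{align*}
F_M=\{t\in\Sigma_*:\ v(t)\in\cK(\varepsilon_1,M)\}
\end{align*}
are closed, by weak continuity. They cover $\Sigma_*$ up to countably many points, and points are nowhere dense in $\Sigma_*$. By Baire's theorem there are $M$ and an open interval $J$ with $\emptyset\ne\Sigma_*\cap J\subset F_M$.

Let $\tau$ correspond to $M$ in Lemma \ref{Lemma:local}. Since $\Sigma_*$ is perfect, we can choose $t_1<t_2<t_3$ in $\Sigma_*\cap J$ with $t_3-t_1\le\tau$. We claim that
\begin{align}\label{eq:claim}
v(t)\in\cK(C_1\varepsilon_1,C_1M)\qquad\text{for all }t\in[t_1,t_3].
\end{align}
This is clear for $t\in\Sigma_*$. Any other $t$ lies in a component $(a,b)$ of $[t_1,t_3]\setminus\Sigma_*$. Then $a\in F_M$, and so $v(a)\in X\cap\cK(\varepsilon_1,M)$ under either hypothesis on $v$. The interval $[a,b]$ contains only countably many singular times. By Lemma \ref{Lemma:local}(b), $v$ coincides on $[a,b]$ with the local solution issued from $v(a)$. This proves \eqref{eq:claim}.

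By \eqref{eq:claim} and Lemma \ref{Lemma:local}(a), $v$ coincides on all of $[t_1,t_3]$ with the local solution issued from $v(t_1)$. That solution is bounded near $t_2$, which contradicts $t_2\in\Sigma$.
\end{proof}

\section{Construction scheme}

This section proves Lemma \ref{Lemma:tree}.

\subsection{Notations and Parameters}

We assume $0<\kappa\le1/700$. Implicit constants may depend on $\theta$, $T$ and $\bar v$, but not on $\lambda$ or on the generation index $n$ introduced below. Let $\lambda$ be a large power of $2$, and set
\begin{align}\label{eq:param}
L=\lambda^{24},\quad D=\lambda^{1/4},\quad h_1=\lambda^{-2},\quad h_2=\lambda^{-18},\quad\ell^{2\theta}=\lambda^{-2/3}L^{-1}h_2^{3+2\theta}.
\end{align}
The blocks will have amplitude $\lambda$ and length $L$. The numbers $h_1,h_2$ are the sizes of two grids, and $\ell$ is the ratio of consecutive scales. Since $1<\theta<5/4$ and $58\kappa<1/12$,
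\begin{align}\label{ineq:param}
\lambda^{-58}\le\ell\le\lambda^{-49},\qquad L\ell\le\lambda^{-7}h_2,\qquad\ell^\kappa\ge\lambda^{-1/12}.
\end{align}

Write $\cX=L^\infty(0,T;X)$, with norm $\|\cdot\|$. At scale $\varrho$, velocities and stresses are rescaled as
\begin{align}\label{eq:scaling}
\varrho^{-\alpha}f(t/\varrho^{2\theta},x/\varrho),\qquad\varrho^{-2\alpha}F(t/\varrho^{2\theta},x/\varrho).
\end{align}
This preserves $\|\cdot\|$, commutes with $\cT$, and preserves \eqref{est-kernel} on the rescaled domain and time interval. We say that we work \emph{in units of} $\varrho$ when we undo this rescaling.

\subsection{Intermittent tubes}

Let $\xi_1,\dots,\xi_6$ be the vectors $(e_a\pm e_b)/\sqrt2$, $a<b$. The matrices $\xi_i\otimes\xi_i$ form a basis of the symmetric matrices, and their sum is $2\,\Id$. Fix $i$, and take orthonormal coordinates $y$ with $y_3=\xi_i\cdot x$. Let $\zeta_i$ be the direction of the $y_1$ axis. Choose $\chi\in C_c^\infty(0,1)$ with $\chi=1$ on $[1/4,3/4]$, and a nonzero smooth $\psi$ supported in the unit disc. Define
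\begin{gather*}
\varphi=\chi(t)\chi(y_3/L)\psi(y_1,y_2),\qquad U=(\partial_{y_1}\varphi)\,\xi_i-(\partial_{y_3}\varphi)\,\zeta_i,\\
W^i=\lambda\Delta^{61}U,\qquad G^i=\lambda(\partial_t+A)\Delta^{60}(\nabla U+\nabla U^T).
\end{gather*}
Then $W^i$ is divergence-free and supported in $[0,1]\times\Theta^i$, where $\Theta^i$ is the tube $\{y_1^2+y_2^2\le1,\ 0\le y_3\le L\}$. The matrix $G^i$ is symmetric, and
\begin{align}\label{eq:WG}
(\partial_t+A)W^i=\dv G^i.
\end{align}
Each derivative in $y_3$ gains a factor $L^{-1}$, and the component of $W^i$ orthogonal to $\xi_i$ is $O(\lambda/L)$. After multiplying $\psi$ by a constant, we therefore have
\begin{gather}
|W^i|\lesssim\lambda,\qquad|\dv(W^i\otimes W^i)|\lesssim\lambda^2/L,\qquad\|W^i(t)\|_X\gtrsim\lambda\ \text{ on }[1/4,3/4],\label{est-W}\\
\iint W^i\otimes W^i\,dx\,dt=\lambda^2L\big(\xi_i\otimes\xi_i+O(L^{-1})\big).\label{eq:mean}
\end{gather}
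Away from the origin, the kernel of $A\Delta^{60}$ is a multiple of $|x|^{-123-2\theta}$. Hence
\begin{align}\label{est-G}
|G^i|\lesssim\lambda\big(1+\operatorname{dist}(x,\Theta^i)\big)^{-120}.
\end{align}

For $h\in\{h_1,h_2\}$, an \emph{$h$-cell} is the product of a dyadic time interval with length in $(h^{2\theta}/2,h^{2\theta}]$ and a dyadic cube of side $h$. Let $N^i$ be the union of the dyadic cubes of side $h_1$ that meet the $D$-neighborhood of $\Theta^i$. Then $|N^i|\lesssim LD^2$, and $[0,1]\times N^i$ is tiled both by $h_1$-cells and by $h_2$-cells. Split
\begin{align*}
G^i=G^{i,in}+G^{i,out},\qquad G^{i,in}=\mathbf 1_{N^i}G^i.
\end{align*}
By \eqref{est-G},
\begin{align}\label{est-Gout}
\|G^{i,out}\|_{L^\infty_t(L^1\cap L^\infty)}\lesssim\lambda LD^{-117}\le\lambda^{-4}.
\end{align}
On the torus all rescaled blocks are periodized. This does not affect \eqref{eq:WG}. Nor does it affect \eqref{est-Gout}, because in the units of any block the period is $\gtrsim\ell^{-1}\gg L$.

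\subsection{Perturbations}

A \emph{node} $j$ of generation $n\ge1$ is a copy $W_j$ of one of the $W^i$, rescaled by \eqref{eq:scaling} with $\varrho=\ell^n$ and translated in space and time. Its time interval $I_j$ has length $\ell^{2\theta n}$. It comes with the corresponding copies $G_j$ and $N_j$, and with the corresponding cells in $I_j\times N_j$.

Generation $1$ consists of a single node $o$, with $I_o=[0,\ell^{2\theta}]\subset[0,T]$. The children of a node $j$ are placed as follows, in the units of $j$. Each $h_2$-cell of $j$ receives six children, one for each direction, whose tubes start at the center of the cube of that cell. They fit in the cube by \eqref{ineq:param}. The time interval $I$ of such a cell is shared by $O(LD^2h_2^{-3})$ cells of $j$, and
\begin{align*}
LD^2h_2^{-3}\ell^{2\theta}=\lambda^{-1/6}h_2^{2\theta}\ll|I|.
\end{align*}
We may therefore give all the children in these cells pairwise disjoint closed time intervals, lying in the interior of $I$ and filling at most half of it. As a result:
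\begin{equation}\label{eq:one}
\text{at any time, at most one node of each generation is active.}
\end{equation}

Given $z\in\cX$ with $\|z\|\le\lambda^{-3}$, we define amplitudes $a_j=a_j(z)>0$ recursively, starting from $a_o=1$. Suppose that $a_j\le2$ is known. Put
\begin{align*}
Z_j=W_j\otimes z+z\otimes W_j,\qquad F_j=a_j\big(G_j^{in}+\Pi_jZ_j\big),
\end{align*}
where $\Pi_j$ replaces a function by its average on each $h_1$-cell of $j$. In the units of $j$, the average of $|z|$ over an $h_1$-cell is at most $h_1^{-\alpha}\|z\|\le\lambda^3\|z\|$. Hence
\begin{align}\label{est-F}
|\Pi_jZ_j|\lesssim\lambda^4\|z\|,\qquad|F_j|\lesssim\lambda.
\end{align}
Let $Q$ be an $h_2$-cell of $j$, and $k$ its child with direction $\xi_i$. By \eqref{eq:mean}, still in the units of $j$,
\begin{align*}
\fint_QW_k\otimes W_k=\rho\big(\xi_i\otimes\xi_i+O(L^{-1})\big),\qquad\rho:=\frac{\lambda^2L\ell^{\kappa+2\theta}}{|Q|}\sim\lambda^{4/3}\ell^\kappa.
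\end{align*}
By \eqref{ineq:param}, $\lambda^{5/4}\lesssim\rho\lesssim\lambda^{4/3}$. This lower bound is the main reason for taking $\theta$ close to $5/4$. We define the amplitudes of the six children in $Q$ by the linear system
\begin{align}\label{eq:ampl}
\sum_ka_k^2\fint_QW_k\otimes W_k=2\rho\,\Id-\fint_QF_j.
\end{align}
Its unique solution satisfies $a_k^2=1+O(\lambda^{-1/4})$, so the recursion continues. For two fields $z,z'$ with amplitudes $a,a'$, \eqref{est-F} and \eqref{eq:ampl} give
\begin{align*}
|a_k-a_k'|\lesssim\lambda^{-1/4}\big(|a_j-a_j'|+\lambda^3\|z-z'\|\big).
\end{align*}
By induction, for large $\lambda$,
\begin{align}\label{est-a-Lip}
\sup_j|a_j-a'_j|\le\delta:=\lambda^3\|z-z'\|.
\end{align}

Let $\sum^{(n)}$ denote a sum over the nodes of generation $n$, and define
\begin{align*}
w_n=\sum\nolimits^{(n)}a_jW_j,\qquad w=\sum_{n\ge1}w_n,\qquad v_{<n}=\bar v+\sum_{m<n}w_m.
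\end{align*}
Let $\rho_j=\ell^{-2\alpha n}\rho\,\mathbf 1_{I_j\times N_j}$, and introduce the stresses
\begin{align*}
R_n^{osc}&=\sum\nolimits^{(n)}\Big(F_j-2\rho_j\Id+\sum_{k\text{ child of }j}a_k^2W_k\otimes W_k\Big),\\
R_n^{lin}&=\sum\nolimits^{(n)}a_j\,(Z_j-\Pi_jZ_j),\\
R_n^{rem}&=\sum\nolimits^{(n)}a_jG_j^{out}+w_n\otimes v_{<n}+v_{<n}\otimes w_n.
\end{align*}
Let $R_n=R_n(z)$ be their sum. By \eqref{eq:ampl}, $R_n^{osc}$ has zero mean on every $h_2$-cell of generation $n$. Clearly $R_n^{lin}$ has zero mean on every $h_1$-cell of generation $n$.

By \eqref{eq:WG}, $w=-\cT(\sum_ja_jG_j)$. By \eqref{eq:one}, $w_n\otimes w_n=\sum^{(n)}a_j^2W_j\otimes W_j$. Also, $\cT$ annihilates scalar multiples of $\Id$. Expanding $v\otimes v$, we find that $v=\bar v+w+z$ satisfies \eqref{eq:mild} with $v(0)=\bar v(0)$ if
\begin{align}\label{eq:z}
z-\cT(\bar v\otimes z+z\otimes\bar v)=\cT(z\otimes z)+\cT(W_o\otimes W_o)+\sum_{n\ge1}\cT R_n(z).
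\end{align}
The rearrangements are legitimate: for fixed $\lambda$, the terms of generation $n$ are $O(\ell^{n\kappa/2})$ in $L^\infty_tL^1$.

\subsection{Estimates for perturbations}

The next lemma sums over generations. As $\kappa$ is small, almost all the weight falls on the $L^2$ norm.

\begin{Lemma}\label{Lemma:sum}
Suppose that, for each $n$ and in units of $\ell^n$, we have $\|f_n\|_{L^\infty_tL^2}\le m_2$ and $\|f_n\|_{L^\infty_tL^4}\le m_4$. Then
\begin{align*}
\Big\|\sum_nf_n\Big\|\lesssim m_2^{1-\vartheta}m_4^{\vartheta},\qquad\vartheta=\frac{2\kappa}3.
\end{align*}
\end{Lemma}

\begin{proof}
In the original units, H\"older's inequality gives
\begin{align*}
\int_E|f_n(t)|\le\min\big(m_2\,\ell^{n\kappa/2}|E|^{1/2},\ m_4\,\ell^{-n(\alpha-3/4)}|E|^{3/4}\big).
\end{align*}
Note that $(1-\vartheta)\kappa/2=\vartheta(\alpha-3/4)$ and $1/2+\vartheta/4=1-1/p$. Summing the two geometric series, which have ratios bounded away from $1$, gives the bound $Cm_2^{1-\vartheta}m_4^\vartheta|E|^{1-1/p}$.
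\end{proof}

By \eqref{eq:one}, \eqref{est-W} and Lemma \ref{Lemma:sum}, $w\in\cX$. Let $\mathcal I_n$ be the union of the time intervals of generation $n$. These compact sets are nested, and $|\mathcal I_{n+1}|\le|\mathcal I_n|/2$. So $\bigcap_n\mathcal I_n$ is a compact null set. Near any time outside it, only finitely many nodes are active and $w$ is bounded. On $\mathcal I_1\setminus\mathcal I_2$ we have $w=W_o$. This set meets the middle half of $I_o$ in positive measure, so $\|w\|\gtrsim\lambda$ by \eqref{est-W}. This proves all the assertions about $w$ in Lemma \ref{Lemma:tree}.

Since $\mathbb P$ is bounded on $L^p$, \eqref{est-W} also gives
\begin{align}\label{est-root}
\|\cT(W_o\otimes W_o)\|\lesssim\lambda^2L^{1/p-1}\le\lambda^{-10}.
\end{align}

\subsection{Estimates for the stress}

We use three linear estimates. First, \eqref{est-Young} with $a=2$ for $s\le1$ and $a=1$ for $s\ge1$ gives
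\begin{align}\label{est-plain}
\|\cT S\|_{L^\infty_t(L^2\cap L^4)}\lesssim\|S\|_{L^\infty_t(L^1\cap L^2)}.
\end{align}
The constant does not depend on the length of the time interval, because $\int_1^\infty s^{-5/(4\theta)}ds<\infty$.

The other two estimates rely on the following bound, which follows by covering the domain with balls of radius $r$:
\begin{align}\label{est-P}
\|P_r*g\|_{L^\infty}\lesssim r^{-3}\sup_x\int_{B_r(x)}|g|.
\end{align}
Given a time $t$, call an $h$-cell \emph{old} if its time interval ends no later than $t-h^{2\theta}$. Call it \emph{recent} if it is not old and begins before $t$. Recent cells lie within time $2h^{2\theta}$ of $t$.

\begin{Lemma}[Old cells]\label{Lemma:old}
Let $S$ be supported on non-overlapping $h$-cells, with zero mean on each. Suppose that at each time the cubes of the active cells lie within distance $D'\ge1$ of one segment of length $L$. Let $\bar S$ be the function that equals $\fint_Q|S|$ on each cell $Q$ and vanishes elsewhere. If $S^{old}$ is the restriction of $S$ to the old cells, then
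\begin{align*}
\|\cT S^{old}(t)\|_{L^2}\lesssim hD'\|\bar S\|_{L^\infty_tL^2}.
\end{align*}
\end{Lemma}

\begin{proof}
For $(s,y)$ in an old cell, $r=(t-s)^{1/(2\theta)}\ge h$. Both $r$ and $P_r(x-y)$ vary by bounded factors over the cell. By \eqref{est-kernel}, the oscillation of $O_{t-s}(x-y)$ over the cell is $\lesssim hr^{-2}P_r(x-y)$. Since $S$ has zero mean on the cell,
\begin{align*}
|\cT S^{old}(t)|\lesssim h\int_0^tr^{-2}\,P_r*\bar S(s)\,ds.
\end{align*}
Let $\Theta$ be the $D'$-neighborhood of the segment at time $s$. By \eqref{est-P}, $P_r*\mathbf 1_\Theta\lesssim\min(1,(D'/r)^2)$. The Cauchy-Schwarz inequality $|P_r*\bar S|^2\le(P_r*\mathbf 1_\Theta)(P_r*\bar S^2)$ then gives
\begin{align*}
\|P_r*\bar S(s)\|_{L^2}\lesssim D'\min(1,r^{-1})\|\bar S(s)\|_{L^2}.
\end{align*}
Finally, $\int_0^\infty s^{-1/\theta}\min(1,s^{-1/(2\theta)})\,ds<\infty$, since $1<\theta<3/2$.
\end{proof}

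\begin{Lemma}[Recent tubes]\label{Lemma:recent}
Let $Y=\sum_kc_kW_k\otimes W_k$, where $|c_k|\le1$ and the $W_k$ are translates of the unit-scale blocks with disjoint time intervals. Suppose that these intervals lie in $[t-r_0^{2\theta},\infty)$, where $r_0\ge1$, and that every ball of radius $r_0$ meets $O(1)$ of the tubes. Then
\begin{align*}
\|\cT Y(t)\|_{L^2}\lesssim\lambda^2L^{\theta-3/2}\le\lambda^{-4}.
\end{align*}
\end{Lemma}

\begin{proof}
Since $\mathbb P$ is bounded on $L^2$, we may omit it. Let $y_1$ be the part of $\int e^{-sA}\dv Y(t-s)\,ds$ with $0\le s\le1$. For dyadic $2\le r\le2r_0$, let $y_r$ be the part with $(r/2)^{2\theta}\le s\le r^{2\theta}$. By \eqref{est-W}, $\|y_1\|_{L^2}\lesssim\lambda^2L^{-1/2}$.

Only $O(r^{2\theta})$ blocks contribute to $y_r$, each for a time at most $1$. Let $g$ be the sum of the indicator functions of their tubes. Then $\|g\|_{L^1}\lesssim Lr^{2\theta}$, and \eqref{est-P} gives $\|P_r*g\|_{L^\infty}\lesssim r^{-3}\min(r,L)$. By interpolation,
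\begin{align*}
\|P_r*g\|_{L^2}\lesssim L^{1/2}r^{\theta-3/2}\min(r,L)^{1/2}.
\end{align*}
The divergence may be placed on $Y$ or on the kernel. So \eqref{est-W} and \eqref{est-kernel} give $|y_r|\lesssim\lambda^2\min(L^{-1},r^{-1})\,P_r*g$. Therefore
\begin{align*}
\|y_r\|_{L^2}\lesssim\lambda^2L^{-1/2}r^{\theta-1}\quad(r\le L),\qquad\|y_r\|_{L^2}\lesssim\lambda^2Lr^{\theta-5/2}\quad(r\ge L).
\end{align*}
Since $1<\theta<5/2$, the sum over dyadic $r$ is $\lesssim\lambda^2L^{\theta-3/2}$.
\end{proof}

We now fix $n$ and $t$, work in units of $\ell^n$, and prove that
\begin{align}\label{est-Rn}
\|\cT R_n(t)\|_{L^2}\lesssim\lambda^{-4+4\kappa},\qquad\|\cT R_n(t)\|_{L^4}\lesssim\lambda^{200}.
\end{align}

\emph{The remainder.} In these units $|v_{<n}|\lesssim\lambda\ell^\alpha$. By \eqref{eq:one} and \eqref{est-Gout}, the norm of $R^{rem}_n$ in $L^1\cap L^2$ is $\lesssim\lambda^{-4}+\lambda^2L\ell^\alpha\lesssim\lambda^{-4}$. We apply \eqref{est-plain}.

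\emph{The linear stress.} The tube of $j$ has volume $\lesssim L$, and $1/2-1/p=\kappa/6$. Hence
\begin{align*}
\|Z_j\|_{L^\infty_tL^2}\lesssim\lambda L^{\kappa/6}\|z\|=\lambda^{1+4\kappa}\|z\|.
\end{align*}
By Jensen's inequality, the same bound holds for $R^{lin}_n$ and for the cell averages of its modulus. For the old $h_1$-cells we use Lemma \ref{Lemma:old} with $D'=2$. For the recent ones, \eqref{est-Volterra} gains a factor $h_1^\alpha\le h_1$. Thus
\begin{align*}
\|\cT R_n^{lin}(t)\|_{L^2}\lesssim h_1\lambda^{1+4\kappa}\|z\|\le\lambda^{-4+4\kappa}.
\end{align*}

\emph{The oscillation stress.} On each $h_2$-cell, the average of $|R_n^{osc}|$ is $\lesssim\lambda+\rho\lesssim\lambda^{4/3}$. By Lemma \ref{Lemma:old} with $D'=2D$, the old cells contribute at most
\begin{align*}
Ch_2D\cdot\lambda^{4/3}(LD^2)^{1/2}=C\lambda^{-4-1/6}.
\end{align*}
On the recent cells, the terms $F_j-2\rho_j\Id$ contribute $\lesssim h_2^\alpha\lambda^{4/3}(LD^2)^{1/2}\le\lambda^{-4}$, by \eqref{est-Volterra}.

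It remains to treat the children in the recent cells. These cells use at most four distinct time intervals. For each interval the cubes belong to one grid of side $h_2$, and each cube contains six tubes. In units of $\ell^{n+1}$, Lemma \ref{Lemma:recent} therefore applies with $r_0=2h_2/\ell$, and gives the bound $C\lambda^{-4}$. Returning to units of $\ell^n$ multiplies the $L^2$ norm by $\ell^{\kappa/2}\le1$. This proves the first bound in \eqref{est-Rn}.

For the second, note that a child satisfies $|W_k\otimes W_k|\lesssim\lambda^2\ell^{-3}\le\lambda^{176}$ on a set of volume at most $1$. All other terms of $R_n$ are smaller than $\lambda^{200}$ in $L^1\cap L^2$, by the bounds above. So \eqref{est-plain} applies.

Next let $z,z'$ both have norm at most $\lambda^{-3}$, and let $\delta$ be as in \eqref{est-a-Lip}. The three parts of $R_n(z)-R_n(z')$ have the same supports and the same cancellations as those of $R_n(z)$. The terms $\rho_j\Id$ drop out. By \eqref{est-a-Lip}, \eqref{est-F} and the identity $\|z-z'\|=\lambda^{-3}\delta$, every size estimate used above holds for the differences with an extra factor $\delta$. Hence so does \eqref{est-Rn}.

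Since $(-4+4\kappa)(1-\vartheta)+200\vartheta\le-4+140\kappa\le-19/5$, Lemma \ref{Lemma:sum} yields
\begin{align}\label{est-sum}
\Big\|\sum_n\cT R_n(z)\Big\|\lesssim\lambda^{-19/5},\qquad\Big\|\sum_n\cT\big(R_n(z)-R_n(z')\big)\Big\|\lesssim\lambda^{-4/5}\|z-z'\|.
\end{align}

We can now solve \eqref{eq:z}. By \eqref{est-Volterra}, the operator $\mathcal Lz=\cT(\bar v\otimes z+z\otimes\bar v)$ has norm at most $1/2$ for the equivalent norm $\sup_te^{-\mu t}\|z(t)\|_X$, provided $\mu$ is large in terms of $\|\bar v\|_{L^\infty}$. So $\Id-\mathcal L$ has a bounded inverse on $\cX$, with a bound independent of $\lambda$. Let $\Phi(z)$ be the result of applying this inverse to the right side of \eqref{eq:z}. On the ball $\|z\|\le\lambda^{-3}$, Lemma \ref{Lemma:linear}, \eqref{est-root} and \eqref{est-sum} give
\begin{align*}
\|\Phi(z)\|\lesssim\lambda^{-6}+\lambda^{-10}+\lambda^{-19/5},\qquad\|\Phi(z)-\Phi(z')\|\lesssim\lambda^{-4/5}\|z-z'\|.
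\end{align*}
For large $\lambda$, $\Phi$ is a contraction of this ball into itself. Its fixed point solves \eqref{eq:z}. The field $v=\bar v+w+z$ belongs to $\cX$ and satisfies \eqref{eq:mild} for almost every $t$. By \eqref{eq:L2cont}, its representative given by \eqref{eq:mild} is a weak solution with $v(0)=\bar v(0)$. Lemma \ref{Lemma:tree} follows. \qed

\end{document}
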